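\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cW}{\mathcal W}
\newcommand{\ee}{\mathbf e}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\sgn}{\operatorname{sgn}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{de}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Modular invariant representations]{Modular invariant representations of affine vertex operator algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\g$ be an affine Kac--Moody algebra, twisted or untwisted, and $L(\lambda)$ an irreducible highest weight $\g$-module of non-critical level. We prove the conjecture of Kac and Wakimoto that $L(\lambda)$ is modular invariant only if $\lambda$ is admissible. At the critical level the only modular invariant module is $L(-\rho)$. The proof identifies the coefficients in the numerator of the character with multiplicities in the generalized Verma modules of an auxiliary twisted sector. We also prove the conjecture of Linshaw and Qi that a simple affine vertex algebra is rigid unless it is universal.
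\end{abstract}

\maketitle

\section{Introduction}

The modular invariance of characters ties the representation theory of affine Lie algebras and vertex operator algebras to number theory and to conformal field theory. It was established for integrable modules by Kac and Peterson \cite{KP}, and for rational vertex operator algebras satisfying a finiteness condition by Zhu \cite{Z}.

In 1988 Kac and Wakimoto \cite{KW1} found a much larger family of modular invariant highest weight modules, most of them of fractional level. These are the modules $L(\lambda)$ with $\lambda$ an {\em admissible weight}. They conjectured that there are no others \cite{KW1}, \cite{KW2}, and settled the case $A_1^{(1)}$. Admissible modules have since become central to the theory of affine vertex algebras; see for instance \cite{A}. Non-admissible modules whose characters come close to being modular have also been found \cite{AK}, \cite{KW3}. To our knowledge the conjecture has remained open in higher rank.

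We prove it here for all affine algebras, and under a weaker hypothesis (Theorem \ref{main}). Suppose that the character of $L(\lambda)$ obeys a transformation law
$$\chi\Big(\frac{a\tau+b}{c\tau+d},\frac{z}{c\tau+d}\Big)=\varphi(\tau)\exp\Big(\frac{\pi i kc\,(z|z)}{c\tau+d}\Big)\chi(\tau,z)$$
for a {\em single} element of $SL_2(\Z)$ with $c\ne0$, and with an arbitrary factor $\varphi(\tau)$. Here $k$ is the level. Then $\lambda$ is admissible, or else $\lambda=-\rho$ up to a multiple of the null root. The second case occurs only at the critical level.

Our method has parallels in the work of Dong, Li and Mason on twisted representations \cite{DLM}. They study a $\sigma$-twisted module through its lowest weight space, which is a module for an associative algebra $A_\sigma(V)$, and they recover it as a quotient of a generalized Verma module obtained by Lie algebra induction. Two features of this scheme have counterparts here.

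The first is that the conformal vector is central in $A_\sigma(V)$ and determines the weight of a lowest weight vector. For affine algebras this is the classical Casimir identity. It allows us to turn the transformation law into the statement that the coefficients in the numerator of the character are periodic.

The second is the generalized Verma module itself. The walls on which the weight lies single out a twisted sector of another affine vertex algebra, of negative level. Up to sign, the coefficients of the numerator are composition multiplicities in the generalized Verma modules of that sector. They therefore define a function which is non-negative on a cone and alternating with respect to the walls. Such a function cannot be periodic unless it is zero or there are no walls.

The deep input is the character formula of Kashiwara and Tanisaki \cite{KT}. The interpretation of alternating sums of Kazhdan--Lusztig polynomials in terms of generalized Verma modules goes back to \cite{CC} and \cite{De}, and the passage from modular to elliptic transformations is familiar from the theory of Jacobi forms \cite{EZ}. What is new is the way in which these facts exclude periodicity.

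The action on lowest weight spaces has a second application. Linshaw and Qi \cite{LQ} showed that simple affine vertex operator algebras of positive integral level, and $L_{-4/3}(\mathfrak{sl}_2)$, have no non-trivial first-order deformations. The admissible levels of $\mathfrak{sl}_2$ are treated in \cite{PR}. Linshaw and Qi conjectured that the same holds whenever the simple algebra differs from the universal one. We prove this in Theorem \ref{rigid}.

Section 2 fixes notation and describes twisted modules for affine vertex algebras. In Section 3 we study the numerator and prove its periodicity. Section 4 contains the positivity of multiplicities. These results are combined in Section 5, and Section 6 gives the applications to vertex algebras. Our conventions for Kac--Moody algebras are those of \cite{K}.

\section{Twisted modules and generalized Verma modules}

Throughout, $\g$ is an affine Kac--Moody algebra with Cartan subalgebra $\h$, simple roots $\alpha_0,\dots,\alpha_\ell$, root lattice $Q$, null root $\delta$, Weyl group $W$ and normalized invariant form $(\cdot|\cdot)$. We write $|\mu|^2=(\mu|\mu)$, $\sgn w=\det w$ and $w\circ\mu=w(\mu+\rho)-\rho$.

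Let $E$ be the real span of $\alpha_1,\dots,\alpha_\ell$. It is a Euclidean space, and
$$\h^*=\C\Lambda_0\oplus E_\C\oplus\C\delta,\qquad |\Lambda_0|^2=|\delta|^2=0,\quad(\Lambda_0|\delta)=1,$$
with $E$ orthogonal to $\Lambda_0$ and $\delta$. Denote by $\bar\mu$ the component of $\mu$ in $E_\C$. Then $\bar Q$ is a lattice in $E$, and we let $P$ be its dual lattice. The group $W$ contains with finite index the translations
\begin{equation}\label{transl}
t_\beta(\mu)=\mu+(\mu|\delta)\beta-\Big((\mu|\beta)+\tfrac12|\beta|^2(\mu|\delta)\Big)\delta,\qquad\beta\in M,
\end{equation}
where $M\subset E$ is a lattice commensurable with $\bar Q$ and $P$.

For $\lambda\in\h^*$ let $M(\lambda)$ be the Verma module and $L(\lambda)$ its simple quotient. Put
$$k=(\lambda|\delta),\qquad\kappa=(\lambda+\rho|\delta)=k+h^\vee .$$
The level $k$ is {\em critical} if $\kappa=0$. Let $\Delta(\lambda)$ be the set of real roots $\alpha$ with $\langle\lambda+\rho,\alpha^\vee\rangle\in\Z$, and let $W(\lambda)$ be the group generated by their reflections.

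\begin{de}[\cite{KW1}]
A weight $\lambda$ is {\em admissible} if $\langle\lambda+\rho,\alpha^\vee\rangle>0$ for all positive $\alpha\in\Delta(\lambda)$, and $\Delta(\lambda)$ has the same rational span as $Q$.
\end{de}

We recall how these modules fit into the theory of \cite{DLM}. Let $\fa$ be a finite-dimensional simple Lie algebra, $V=V^k(\fa)$ the universal affine vertex algebra, and $\sigma$ an automorphism of $\fa$ of finite order. The weak $\sigma$-twisted $V$-modules are the restricted modules, of the appropriate level, for the twisted affinization of $\fa$ \cite{L}. After adjoining the degree derivation, this affinization is an affine algebra $\g$. Its degree zero part is the Levi subalgebra $\mathfrak l_J$ attached to a proper subset $J$ of the simple roots. Every pair $(\g,J)$ arises in this way \cite[Chapter 8]{K}.

The lowest weight space of a twisted module is a module for $\mathfrak l_J$. Conversely, the universal twisted module generated by an $\mathfrak l_J$-module $U$ in lowest degree is the generalized Verma module
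$$M_J(U)=U(\g)\otimes_{U(\mathfrak p_J)}U,$$
where $\mathfrak p_J$ is the standard parabolic subalgebra with Levi factor $\mathfrak l_J$. If $U$ is the simple module of highest weight $\lambda$, the simple quotient of $M_J(U)$ is $L(\lambda)$.

\begin{lem}\label{verma}
Suppose that $\langle\mu,\alpha^\vee\rangle$ is a non-negative integer for all $\alpha\in J$. Let $U$ be the simple $\mathfrak l_J$-module of highest weight $\mu$, and $W_J$ the Weyl group of $\mathfrak l_J$. Then
$$\ch M_J(U)=\sum_{u\in W_J}\sgn(u)\,\ch M(u\circ\mu).$$
\end{lem}

\begin{proof}
The module $U$ is finite-dimensional. Weyl's formula expresses its character as the alternating sum of the characters of the Verma modules for $\mathfrak l_J$ with highest weights $u\circ\mu$. Now induce and use the PBW theorem.
\end{proof}

The next lemma records the two forms of the Casimir identity that we need. Set
$$R=e^\rho\prod_{\alpha>0}(1-e^{-\alpha})^{\mult\alpha},\qquad N_\lambda=R\,\ch L(\lambda)=\sum_\mu n_\mu e^\mu .$$
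We call $N_\lambda$ the {\em numerator} of $L(\lambda)$. Note that $N_0=R$.

\begin{lem}\label{casimir}
(i) The $n_\mu$ are integers and $n_{\lambda+\rho}=1$. If $n_\mu\neq0$, then $\lambda+\rho-\mu$ is a sum of simple roots and $|\mu|^2=|\lambda+\rho|^2$.

(ii) Let $k$ be an element of a commutative $\C$-algebra, and form $V^k(\fa)$ over that algebra. Suppose that $v\in V^k(\fa)$ has weight $n$ and is annihilated by $x(m)$ for all $x\in\fa$ and $m>0$. Then the Casimir operator of $\fa$ acts on $v$ as $2n(k+h^\vee)$.
\end{lem}

\begin{proof}
Part (i) is \cite[Proposition 9.8]{K}. For (ii), let $\{x_i\}$ and $\{x^i\}$ be dual bases of $\fa$, and put
$$S=\sum_i\Big(x_i(0)x^i(0)+2\sum_{m>0}x_i(-m)x^i(m)\Big).$$
Then $S\mathbf 1=0$ and $[S,x(m)]=-2m(k+h^\vee)x(m)$ by \cite[Lemma 12.8]{K}. So $S$ acts in weight $n$ as $2n(k+h^\vee)$. Only the zero modes contribute to $Sv$.
\end{proof}

\section{The numerator $N_\lambda$}

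Write $\ee(x)=\exp(2\pi ix)$ and $q=\ee(\tau)$, with $\tau$ in the upper half-plane $\HH$. We regard $e^\mu$ as the function
$$e^\mu(\tau,z)=\ee\big((\bar\mu|z)-(\mu|\Lambda_0)\tau\big)$$
on $\HH\times E_\C$, so that $e^{-\delta}=q$.

Let $Y$ be the open set on which $|e^{-\alpha_i}|<1$ for all $i$. For every $\tau\in\HH$ there is a $z$ with $(\tau,z)\in Y$. The series $R$ and $\ch M(\lambda)$ converge absolutely on $Y$ \cite[\S10.6]{K}, and hence so do $\ch L(\lambda)$ and $N_\lambda$.

\begin{lem}\label{conv}
(i) If $\kappa\ne0$ and infinitely many $n_\mu$ are non-zero, then $\kappa$ is a positive real number.

(ii) If $\kappa=0$, only finitely many vectors $\bar\mu$ occur with $n_\mu\neq0$.

(iii) In all cases $N_\lambda$ converges absolutely and locally uniformly on $\HH\times E_\C$.
\end{lem}

\begin{proof}
Suppose that $n_\mu\ne0$, and write $\lambda+\rho-\mu=\eta+m\delta$ with $\eta\in\bar Q$. By Lemma \ref{casimir} (i) we have $m\ge0$ and
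\begin{equation}\label{parab}
2\kappa m=|\eta|^2-2(\bar\lambda+\bar\rho\,|\eta).
\end{equation}
If $\kappa=0$ this bounds $\eta$, which proves (ii). If $\kappa\neq0$ then $\eta$ determines $\mu$. So if infinitely many $\mu$ occur, $\eta$ is unbounded and $2\kappa m/|\eta|^2\to1$. This proves (i).

If $\kappa=0$, then $N_\lambda$ is a finite sum of terms $g(\tau)\ee((\nu|z))$. Each series $g$ converges absolutely on $\HH$, because $Y$ projects onto $\HH$.

It remains to prove (iii) for $\kappa>0$. Choose $(\tau_0,z_0)\in Y$. The terms of $N_\lambda$ are bounded at this point, so (\ref{parab}) gives
$$|n_\mu|\le\exp\Big(\frac{\pi\operatorname{Im}\tau_0}{\kappa}|\eta|^2+O(|\eta|+1)\Big).$$
Hence the series converges as required on $\operatorname{Im}\tau>\operatorname{Im}\tau_0$, for all $z$. Since $\tau_0$ is arbitrary, (iii) follows.
\end{proof}

Thus $\ch L(\lambda)=N_\lambda/R$ is a meromorphic function on $\HH\times E_\C$. For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\Z)$, consider the law
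\begin{equation}\label{law}
\chi\Big(\gamma\tau,\frac z{c\tau+d}\Big)=\varphi(\tau)\,\ee\Big(\frac{kc\,(z|z)}{2(c\tau+d)}\Big)\chi(\tau,z).
\end{equation}

\begin{de}
The module $L(\lambda)$ is {\em modular invariant} if, for some $s\in\C$, the function $\chi=q^s\ch L(\lambda)$ satisfies (\ref{law}) with $\varphi=1$ for all $\gamma$ in a principal congruence subgroup.

It is {\em weakly modular} if $\chi=\ch L(\lambda)$ satisfies (\ref{law}) for one $\gamma$ with $c\neq0$ and some non-zero meromorphic function $\varphi$.
\end{de}

Clearly a modular invariant module is weakly modular. For a series $F=\sum a_\mu e^\mu$ in weights of a fixed level $j$, and for $\beta\in E$, put
$$(T_\beta F)(\tau,z)=\ee\Big(j(\beta|z)+\tfrac12j|\beta|^2\tau\Big)F(\tau,z+\tau\beta).$$
We use the same formula for the meromorphic continuation of $F$. The operator $T_\beta$ respects products, and $T_\beta e^\mu=e^{t_\beta\mu}$ by (\ref{transl}). The denominator identity $R=\sum_{w}\sgn(w)e^{w\rho}$ shows that $T_\beta R=R$ for $\beta\in M$.

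\begin{lem}\label{ell}
Let $L(\lambda)$ be weakly modular. There is a sublattice $M'$ of finite index in $M$ such that $T_\beta N_\lambda=C_\beta N_\lambda$ for all $\beta\in M'$, where the $C_\beta$ are non-zero constants.
\end{lem}

\begin{proof}
Let $\chi=\ch L(\lambda)$ and $p\in P$. All weights of $L(\lambda)$ lie in $\lambda+Q$, so
$$\chi(\tau,z+p)=\ee((\bar\lambda|p))\chi(\tau,z).$$
Replace $z$ by $z+(c\tau+d)p$ in (\ref{law}). The left side is multiplied by $\ee((\bar\lambda|p))$. On the right side, $\chi(\tau,z)$ is replaced by
$$\ee\Big(kc(p|z)+\tfrac12kc(c\tau+d)|p|^2+d(\bar\lambda|p)\Big)\chi(\tau,z+c\tau p).$$
Comparing with (\ref{law}), we obtain
$$T_{cp}\,\chi=\ee\Big((1-d)(\bar\lambda|p)-\tfrac12kcd\,|p|^2\Big)\chi .$$
Now take $M'=cP\cap M$ and multiply by $R$.
\end{proof}

\begin{prop}\label{periodic}
Let $L(\lambda)$ be weakly modular.

(i) If $\kappa=0$ then $\lambda\in-\rho+\C\delta$.

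(ii) If $\kappa\ne0$ then $\kappa$ is a positive rational number, and there is a sublattice $M''$ of finite index in $M$ such that
\begin{equation}\label{per}
n_{t_\beta\mu}=n_\mu\qquad(\beta\in M'',\ \mu\in\h^*).
\end{equation}
\end{prop}

\begin{proof}
Put $\nu_0=\bar\lambda+\bar\rho$ and let $\beta\in M'$.

Suppose first that $\kappa=0$. By Lemma \ref{conv}, $N_\lambda$ is a finite sum $\sum_\nu g_\nu(\tau)\ee((\nu|z))$, and $g_{\nu_0}\neq0$ because $n_{\lambda+\rho}=1$. The operator $T_\beta$ multiplies $g_\nu$ by $q^{(\nu|\beta)}$. By Lemma \ref{ell} the function $q^{(\nu_0|\beta)}$ is constant. So $\nu_0$ is orthogonal to $M'$, whence $\nu_0=0$. This proves (i).

Now let $\kappa\ne0$ and $p\in P$. The substitution $z\mapsto z+p$ multiplies $N_\lambda$ by $\ee((\nu_0|p))$, and it multiplies $T_\beta N_\lambda$ by $\ee((\nu_0+\kappa\beta|p))$. These two functions are non-zero and proportional. Hence $\kappa\beta\in\bar Q$, and in particular $\kappa\in\Q$.

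For $\nu\in\nu_0+\bar Q$ there is exactly one weight $\mu(\nu)$ of level $\kappa$ with component $\nu$ in $E_\C$ and $|\mu(\nu)|^2=|\lambda+\rho|^2$. Moreover $t_\beta\mu(\nu)=\mu(\nu+\kappa\beta)$. By Lemmas \ref{casimir} and \ref{conv},
$$N_\lambda=\sum_\nu n_{\mu(\nu)}e^{\mu(\nu)},\qquad T_\beta N_\lambda=\sum_\nu n_{\mu(\nu)}e^{\mu(\nu+\kappa\beta)}$$
are absolutely convergent Fourier series in $z$, apart from the common factor $\ee((\nu_0|z))$. Comparison of coefficients yields $n_\mu=C_\beta\, n_{t_\beta\mu}$.

Taking $\mu$ in the orbit of $\lambda+\rho$ under the powers of $t_\beta$, we see that $C_\beta^{\,j}$ is an integer for every $j\in\Z$. So $C_\beta=\pm1$, and (\ref{per}) holds with $M''=2M'$. In particular infinitely many $n_\mu$ are non-zero, so $\kappa>0$ by Lemma \ref{conv} (i).
\end{proof}

\section{Multiplicities and the function $f$}

For a Coxeter group with Kazhdan--Lusztig polynomials $P_{x,y}$, the inverse polynomials $Q_{x,y}$ are defined by
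\begin{equation}\label{inv}
\sum_{x\le y\le z}\sgn(xy)\,Q_{x,y}P_{y,z}=\delta_{x,z},
\end{equation}
with $Q_{x,y}=0$ unless $x\le y$. They satisfy $Q_{x,y}=Q_{x^{-1},y^{-1}}$, and they are multiplicative for direct products of Coxeter groups.

The group $W(\lambda)$ is a Coxeter group. Its generators are the reflections in the simple roots $\Pi(\lambda)$ of $\Delta(\lambda)$, taken with respect to the positive roots of $\g$. We need the following two cases of the main theorem of \cite{KT}.

\begin{thm}[Kashiwara--Tanisaki]\label{kt}
(i) Suppose that $\kappa$ is a positive rational number. The orbit $W(\lambda)(\lambda+\rho)$ contains a weight $\Lambda$ with $\langle\Lambda,\alpha^\vee\rangle\ge0$ for all $\alpha\in\Pi(\lambda)$. Its stabilizer in $W(\lambda)$ is the finite group $W_J$ generated by the reflections in
$$J=\{\alpha\in\Pi(\lambda)\mid(\Lambda|\alpha)=0\}.$$
Write $\lambda+\rho=w\Lambda$, with $w\in W(\lambda)$ longest in $wW_J$. Then
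$$N_\lambda=\sum_{y\in W(\lambda)}\sgn(wy)\,Q_{w,y}(1)\,e^{y\Lambda},$$
where the polynomials are those of $W(\lambda)$.

(ii) Let $\xi=-2\rho$. For $z\in W$,
$$\ch L(z\circ\xi)=\sum_{y\le z}\sgn(yz)\,P_{y,z}(1)\,\ch M(y\circ\xi).$$
\end{thm}

For the rest of this section $\cW$ is a finite direct product of irreducible affine Weyl groups. We fix $w\in\cW$ and a finite standard parabolic subgroup $\cW_J$, and define
\begin{equation}\label{f}
f(x)=\sum_{u\in\cW_J}\sgn(u)\,Q_{w,xu}(1)\qquad(x\in\cW).
\end{equation}
Evidently
\begin{equation}\label{alt}
f(xu)=\sgn(u)f(x)\qquad(u\in\cW_J).
\end{equation}

\begin{prop}\label{pos}
(i) If $x$ is the longest element of $x\cW_J$, then $f(x)\ge0$.

(ii) If $w\le x$, then $Q_{w,x}(1)\ge1$.
\end{prop}

\begin{proof}
Both assertions are compatible with direct products, so we may assume that $\cW$ is irreducible. Realize it as the Weyl group of an untwisted affine algebra $\g'$, which need not be $\g$. In this proof all roots, weights and modules are those of $\g'$, and $J$ is a proper subset of its simple roots. Theorem \ref{kt} (ii) and (\ref{inv}) give
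\begin{equation}\label{mult}
[M(x\circ\xi):L(w\circ\xi)]=Q_{w,x}(1).
\end{equation}

Let $x$ be longest in the coset $\cW_Jx$. For $\alpha\in J$ the root $x^{-1}\alpha$ is negative, so
$$\langle x\circ\xi+\rho,\alpha^\vee\rangle=-\langle\rho,x^{-1}\alpha^\vee\rangle$$
is a positive integer. Thus the simple $\mathfrak l_J$-module $U$ of highest weight $x\circ\xi$ is finite-dimensional. Form the generalized Verma module $M_J(U)$ in the twisted sector attached to $(\g',J)$. By Lemma \ref{verma} and (\ref{mult}),
$$\sum_{u\in\cW_J}\sgn(u)\,Q_{w,ux}(1)=[M_J(U):L(w\circ\xi)]\ge0 .$$
This holds for every $w$. Applying it to $w^{-1}$ and $x^{-1}$ gives (i).

Let $s_\alpha$ be the reflection in a positive real root, and suppose that $s_\alpha x<x$. Then $\langle x\circ\xi+\rho,\alpha^\vee\rangle$ is a positive integer, so $M(s_\alpha x\circ\xi)$ embeds in $M(x\circ\xi)$ \cite{KK}. It follows that $M(w\circ\xi)$ embeds in $M(x\circ\xi)$ whenever $w\le x$. So (ii) follows from (\ref{mult}).
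\end{proof}

\begin{lem}\label{bruhat}
Every subgroup $T$ of finite index in $\cW$ contains an element $t\ge w$.
\end{lem}

\begin{proof}
The group $T$ meets each irreducible factor in an infinite subgroup, and the Bruhat order on $\cW$ is the product order. So we may assume that $\cW$ is irreducible.

Its proper standard parabolic subgroups are finite. Hence there is an integer $B$ such that every reduced word of length $B$ contains all the generators. Let $m$ be the length of $w$. A reduced word of length at least $mB$ contains $m$ disjoint segments of length $B$, and so has a reduced word for $w$ as a subword. Thus all but finitely many elements of $\cW$ lie above $w$.
\end{proof}

\section{The classification of modular invariant modules}

We can now prove the main result.

\begin{thm}\label{main}
Let $\g$ be any affine Kac--Moody algebra and $\lambda\in\h^*$. The following are equivalent:

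(a) $\lambda$ is admissible or $\lambda\in-\rho+\C\delta$.

(b) $L(\lambda)$ is modular invariant.

(c) $L(\lambda)$ is weakly modular.
\end{thm}

The implication (a) $\Rightarrow$ (b) is known. For admissible $\lambda$ it is the theorem of Kac and Wakimoto \cite{KW1}: up to powers of $q$, both $N_\lambda$ and $R$ are finite sums of theta series of weight $\ell/2$. For $\lambda=-\rho$, Ku \cite{Ku} proved that
$$\ch L(-\rho)=e^{-\rho}\prod_{\alpha>0\ \mathrm{real}}(1-e^{-\alpha})^{-1}.$$
So $N_{-\rho}=\prod_{j\ge1}(1-q^j)^{\mult j\delta}$, which up to a power of $q$ is an eta product of weight $\ell/2$. We have already noted that (b) implies (c).

Assume from now on that (c) holds. If $\kappa=0$, Proposition \ref{periodic} (i) gives (a). So we may suppose that $\kappa$ is a positive rational number and that (\ref{per}) holds. Let $\Lambda$, $J$ and $w$ be as in Theorem \ref{kt} (i). We prove that $\lambda$ is admissible in three lemmas.

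\begin{lem}\label{rank}
The set $\Delta(\lambda)$ has the same rational span as $Q$. The group $W(\lambda)$ is a product of irreducible affine Weyl groups. Moreover there is a sublattice $M_0$ of finite index in $M''$ such that $T=\{t_\beta\mid\beta\in M_0\}$ is a subgroup of finite index in $W(\lambda)$.
\end{lem}

\begin{proof}
Let $\beta\in M''$. By (\ref{per}) the weight $t_\beta(\lambda+\rho)$ occurs in $N_\lambda$. By Theorem \ref{kt} (i) it lies in
$$W(\lambda)(\lambda+\rho)\subset\lambda+\rho+\Z\Delta(\lambda).$$
Projecting to $E_\C$, we see that $\kappa\beta$ is in the span of the vectors $\bar\alpha$ with $\alpha\in\Delta(\lambda)$. So these vectors span $E$.

Let $\alpha\in\Delta(\lambda)$. If the integer $j>0$ is sufficiently divisible, then $\alpha+j\delta$ is a real root. Since $\kappa$ is rational, we may also arrange that it lies in $\Delta(\lambda)$. So $\delta$ is in the rational span of $\Delta(\lambda)$, which proves the first assertion.

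The product $s_{\alpha+j\delta}s_\alpha$ is the translation by a non-zero multiple of $\bar\alpha$. Hence $W(\lambda)$ contains a lattice of translations of full rank, and its intersection with $M''$ may be taken as $M_0$. Finally, $W(\lambda)$ acts faithfully on $E$ as a discrete affine reflection group with compact quotient. Such a group is a product of irreducible affine Weyl groups.
\end{proof}

We may therefore apply Section 4 with $\cW=W(\lambda)$ and $\cW_J=W_J$. Collecting terms in Theorem \ref{kt} (i) gives
$$n_{x\Lambda}=\sgn(wx)f(x)\qquad(x\in W(\lambda)).$$
Translations are unipotent, so they have sign $1$. Thus (\ref{per}) and $n_{\lambda+\rho}=1$ yield
\begin{equation}\label{fper}
f(tx)=f(x)\quad(t\in T),\qquad f(w)=1 .
\end{equation}

\begin{lem}\label{regular}
The set $J$ is empty.
\end{lem}

\begin{proof}
Let $x\in W(\lambda)$. The roots $x\alpha$ with $\alpha\in J$ form a simple system of a finite root system, so they are linearly independent. They are orthogonal to $x\Lambda$, whereas $(\delta|x\Lambda)=\kappa\neq0$. So $\delta$ is not in their span, and their projections to $E$ are still linearly independent.

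We may therefore choose $\beta\in M_0$ such that all the numbers $(x\alpha|\beta)$, $\alpha\in J$, are as large as we please. By (\ref{transl}),
$$t_\beta x\alpha=x\alpha-(x\alpha|\beta)\delta,$$
and this is then a negative root for every $\alpha\in J$. This means that $t_\beta x$ is longest in its coset $t_\beta xW_J$. By (\ref{fper}) and Proposition \ref{pos} (i),
$$f(x)=f(t_\beta x)\ge0 .$$

So $f$ is non-negative on all of $W(\lambda)$. If $J$ contained a root $\alpha$, then (\ref{alt}) and (\ref{fper}) would give $f(ws_\alpha)=-1$, a contradiction.
\end{proof}

\begin{lem}\label{dominant}
We have $w=1$.
\end{lem}

\begin{proof}
By Lemma \ref{regular}, $f(x)=Q_{w,x}(1)$. By Lemma \ref{bruhat} there is $t\in T$ with $t\ge w$. Then (\ref{fper}) and Proposition \ref{pos} (ii) give
$$Q_{w,1}(1)=f(1)=f(t)=Q_{w,t}(1)\ge1 .$$
So $w\le1$.
\end{proof}

By Lemmas \ref{regular} and \ref{dominant}, $\lambda+\rho=\Lambda$ is positive on the coroot of every $\alpha\in\Pi(\lambda)$. It is therefore positive on the coroot of every positive root in $\Delta(\lambda)$. Together with Lemma \ref{rank}, this says that $\lambda$ is admissible. The proof of Theorem \ref{main} is complete. \qed

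\begin{rem}
The theorem concerns the character as a function of both $\tau$ and $z$. We make no assertion about specialized characters such as $\ch L(\lambda)(\tau,0)$, to which Lemma \ref{ell} does not apply.
\end{rem}

\section{Further applications}

Let $\fa$ be a finite-dimensional simple Lie algebra, $\g$ its untwisted affinization, and $L_k(\fa)=L(k\Lambda_0)$ the simple graded quotient of $V^k(\fa)$. The level $k$ is called admissible if $k\Lambda_0$ is admissible.

\begin{cor}
The vacuum character of $L_k(\fa)$ is weakly modular if and only if $k$ is admissible. In that case every $L_k(\fa)$-module in the category $\mathcal O$ is completely reducible.
\end{cor}

\begin{proof}
We have $k\Lambda_0\notin-\rho+\C\delta$ because $\bar\rho\ne0$. So the first statement follows from Theorem \ref{main}. The second then follows from Arakawa's theorem \cite{A} that admissible affine vertex algebras are rational in the category $\mathcal O$.
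\end{proof}

We turn to deformations. Let $V$ be a $\Z_+$-graded vertex algebra, and let $\C[\epsilon]$ be the ring of dual numbers, with $\epsilon^2=0$. A {\em first-order deformation} of $V$ is a graded vertex algebra structure over $\C[\epsilon]$ on $V[\epsilon]=V\otimes\C[\epsilon]$, with the same vacuum and grading, which reduces to $V$ modulo $\epsilon$. It is {\em trivial} if it is isomorphic to the constant structure by a graded $\C[\epsilon]$-linear map that is the identity modulo $\epsilon$.

\begin{thm}\label{rigid}
Let $k\in\C$, and suppose that $L_k(\fa)\ne V^k(\fa)$. Then every first-order deformation of $L_k(\fa)$ is trivial.
\end{thm}

\begin{proof}
Write $V=L_k(\fa)=V^k(\fa)/I$, where $I\neq0$, and let $D$ be a deformation of $V$. If $k=0$ then $V=\C\mathbf 1$ and there is nothing to prove. So assume that $k\ne0$, in which case $V_1=\fa$.

Since $D_0=\C[\epsilon]\mathbf 1$, the space $D_1$ is a Lie algebra over $\C[\epsilon]$ with bracket $x_0y$. It carries the invariant symmetric form $x_1y$. By Whitehead's lemma, $D_1\cong\fa[\epsilon]$ by an isomorphism which is the identity modulo $\epsilon$. The invariant form on $\fa$ is unique up to a scalar, so the form on $D_1$ is $(k+\epsilon a)(\cdot|\cdot)$ for some $a\in\C$.

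We obtain a graded homomorphism of vertex algebras over $\C[\epsilon]$,
$$\pi:V^{k+\epsilon a}(\fa)\longrightarrow D .$$
Modulo $\epsilon$ it is the quotient map onto $V$, so it is surjective. Let $\tilde I$ be its kernel. As $D$ is free over $\C[\epsilon]$, each $\tilde I_n$ is free, and $\tilde I/\epsilon\tilde I=I$.

Let $n>0$ be minimal with $\tilde I_n\ne0$. Then $\tilde I_n$ is a lowest weight space: it is stable under $\fa$ and is annihilated by $x(m)$ for $m>0$. By Lemma \ref{casimir} (ii), the Casimir operator of $\fa$ acts on it as
$$2n(k+h^\vee)+2na\,\epsilon .$$
On the other hand, $\tilde I_n$ is a finite-dimensional $\fa$-module over $\C$, so this operator is diagonalizable over $\C$. Hence the nilpotent operator $2na\epsilon$ is zero on $\tilde I_n$. Since $\tilde I_n$ is free and non-zero, $a=0$.

Thus $\tilde I$ is a graded ideal of the constant deformation $V^k(\fa)[\epsilon]$. Consider the composite
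$$\tilde I\longrightarrow V^k(\fa)[\epsilon]\longrightarrow V[\epsilon].$$
Its image lies in $\epsilon V$, and is a graded $V^k(\fa)$-submodule with no component of weight $0$. As $V$ is simple, the image is zero. So $\tilde I\subset I[\epsilon]$, and the two spaces are equal because they have the same graded dimension. Therefore $\pi$ induces an isomorphism $V[\epsilon]\to D$ which is the identity modulo $\epsilon$.
\end{proof}

\end{document}
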